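\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{result}{Main Result}
\newcommand{\sw}{\mathsf{sw}}
\newcommand{\as}{\alpha^{\star}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}

\title{How Much Interaction Do Combinatorial Auctions Need?\\ The Tradeoff up to Constant Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the optimal welfare of a combinatorial auction with $n$ bidders and $m$ items can be approximated in $r$ rounds of polynomial communication. For subadditive bidders, Dobzinski, Nisan, and Oren achieved the ratio $\widetilde O(r\cdot m^{1/(r+1)})$. Assadi ruled out the ratio $\frac1r\cdot m^{(1-\eps)/(2r+1)}$, even for XOS bidders. Both bounds carry factors that dominate as the ratio approaches a constant.

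We determine the tradeoff for XOS bidders, for every $r$, up to an absolute constant in the ratio and a logarithmic factor in the exponent of the communication. For $r=o(\log m/\log\log m)$ the ratio is $m^{1/(2r+1)}/\sqrt r$, and this also holds for subadditive bidders. For XOS bidders, a constant approximation becomes possible at a sharp threshold of $\ln m/\ln\ln m$ rounds. To come within a fixed $\eps$ of $1-1/e$, the limit of unbounded interaction, $\Theta(\eps^{-1}\log m/\log\log m)$ rounds are necessary and sufficient. Finally, for every fixed $r$, the optimal exponent of $n$ is $1/(2r)$, even for submodular bidders.
\end{abstract}

\section{Introduction}

A combinatorial auction divides a set $M$ of $m$ items among $n$ bidders. Bidder $i$ privately knows a valuation $v_i:2^M\to\mathbb R_+$, and the \emph{social welfare} $\sw$ is the maximum of $\sum_i v_i(S_i)$ over disjoint bundles $S_1,\dots,S_n$. Valuations may be exponentially long, so the bidders cannot simply announce them. Dobzinski, Nisan, and Oren~\cite{DNO} asked how much can be achieved in $r$ rounds, in each of which all bidders broadcast a short message at once.

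For subadditive bidders, they gave an $r$-round protocol with polynomial communication and ratio $\widetilde O(r\cdot m^{1/(r+1)})$, and a one-round protocol with ratio $\widetilde O(m^{1/3})$. Assadi~\cite{Assadi} proved the first multi-round lower bound. For $r=o(\log m/\log\log m)$ and small constant $\eps>0$, estimating $\sw$ within a factor $\frac1r\cdot m^{(1-\eps)/(2r+1)}$ takes $\exp(m^{\Omega(\eps/r)})$ bits, even for XOS bidders. To our knowledge, these are still the best published bounds.

Besides the gap in the exponent, these results leave open how many rounds an efficient allocation takes. The lower bound is $\Omega(\log m/\log\log m)$, while the protocol uses $O(\log m)$ rounds and still loses a polylogarithmic factor. Assadi also asked for bounded-round lower bounds for submodular bidders.

\subsection{Our Results and Techniques}

The tradeoff is described by one function. For reals $n,m\ge1$ and an integer $r\ge1$, let $\as(n,m,r)$ be the unique $\alpha\ge1$ with
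\begin{equation}\label{eq:alpha}
\alpha^{2r}\cdot r^{\,r(1-1/\alpha)}=\min\{n,\ m/\alpha\}.
\end{equation}

\begin{result}
Let $r\ge1$, $1\le\ell\le m$, and $\alpha=\as(n,m/\ell,r)$. Any $r$-round protocol, even a randomized one, needs $2^\ell$ bits to estimate the social welfare of XOS bidders within a factor $\alpha/100$. Conversely, a deterministic $r$-round protocol with $m^{O(\ell)}\poly(n,r)$ bits achieves ratio $O(\alpha)$ for XOS bidders and $O(\alpha+\log m)$ for subadditive bidders.
\end{result}

To read~\eqref{eq:alpha}, put
\[
\alpha_0=\frac{\min\{n^{1/(2r)},\ m^{1/(2r+1)}\}}{\sqrt r}.
\]
Then $\as(n,m,r)\ge\alpha_0$. Moreover, $\as(n,m,r)=\Theta(\alpha_0)$ whenever $\alpha_0\ge1+\ln r$, because then $r^{1/\alpha}\le e$.

Taking $\ell=m^\eps$ improves the ratio in~\cite{Assadi} by a factor $\Omega(\sqrt r)$, and raises the communication bound from $\exp(m^{\Omega(\eps/r)})$ to $2^{m^\eps}$. Our protocol shows that the new ratio is the right one for subadditive bidders on the whole range of $r$ in that theorem.

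For polynomial communication, the bounds of the Main Result differ by a factor $O((\log m)^{1/(2r+1)})$, which is constant once $r\ge\log\log m$. Remark~\ref{rem:rs} removes this factor for fixed $r$ as well.

The analysis is precise enough to locate where efficiency begins (Theorem~\ref{thm:threshold}). Suppose XOS bidders have $\gamma\ln m/\ln\ln m$ rounds of polynomial communication, for a fixed $\gamma$. They can secure a constant fraction of the welfare \emph{if and only if $\gamma>1$}. As $\gamma$ grows, the best fraction is $1-1/e-\Theta(1/\gamma)$.

We also answer the question on submodular bidders (Theorem~\ref{thm:submod}). For fixed $r$ and $\eps$, ratio $n^{1/(2r)-\eps}$ requires $\exp(m^{\Omega(1)})$ bits, already with $m=\poly(n)$ items. This matches the $O(n^{1/(2r)})$ guarantee of our protocol.

Our hard instance is recursive, like that of~\cite{Assadi}: each round of interaction uncovers one layer of congested items. Two changes make it tight. First, only the congested items accumulate over the layers, so only their density has to shrink with $r$. This turns $1/r$ into $1/\sqrt r$. Second, different parts of a bundle skip different layers, which gives the exponent $1-1/\alpha$ in~\eqref{eq:alpha}.

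In our protocol, each bidder holds a share of each item at each value level. She reports a distribution over additive clauses that maximizes a logarithmic utility, and shares then move toward reported usage. A share cannot grow by more than a factor $n$ in total, and this constraint yields~\eqref{eq:alpha} again.

For submodular bidders, we need a valuation that is small on exponentially many heavily overlapping sets. We show that a suitable set-cover function becomes submodular after a small quadratic correction.

\subsection{Other Related Work}

With unboundedly many rounds, polynomial communication achieves a $1-1/e$ fraction for XOS bidders~\cite{DS,Feige} and $1/2$ for subadditive bidders~\cite{Feige}. Both fractions are optimal~\cite{DNS}. For submodular bidders, the previous hardness was a constant~\cite{DV}. For unit-demand bidders with much shorter messages, round lower bounds appear in~\cite{ANRW,BO}, and a tight $\Theta(\log n/\log\log n)$ bound for demand queries appears in~\cite{MMS}. Estimating welfare and finding an allocation are different problems when the number of rounds is fixed~\cite{BMW}.

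Several of our tools have precedents. Lemma~\ref{lem:elim} is the round-elimination argument of~\cite{ANRW,Assadi}; see also~\cite{AK}. The protocol uses the exponential weights of continuous greedy~\cite{Vondrak} and an update resembling proportional response~\cite{WZ}. The balance behind its $\log m/\log\log m$ rounds is similar to that in distributed vertex cover~\cite{BCS}. Demand sets at geometric prices are a familiar tool for subadditive bidders~\cite{Dob,AKS}. Lemma~\ref{lem:cover} is inspired by the matroids of Balcan and Harvey~\cite{BH}, which require nearly disjoint low-value sets. Its step of replacing a family by a common core echoes Razborov's approximation method~\cite{Razborov}.

\section{Preliminaries}

\paragraph{Notation.} We write $[k]=\{1,\dots,k\}$, $H_m=\sum_{j\le m}1/j$, and $a(S)=\sum_{j\in S}a_j$ for $a\in\mathbb R^M$.

\paragraph{Concentration bounds.} McDiarmid's inequality concerns a function of at most $N$ independent variables, each of which can change it by at most $1$. Such a function exceeds its mean by $\lambda$ with probability at most $e^{-2\lambda^2/N}$.

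\paragraph{Codes.} Words $\chi_1,\dots,\chi_p\in[q]^k$ have \emph{agreement} $b$ if any two coincide in at most $b$ coordinates.

\begin{fact}\label{fact:code}
If $p\le e^{k/(2q)}$, there are $p$ words in $[q]^k$ with agreement $3k/q$.
\end{fact}
\begin{proof}
By the Chernoff bound, two random words fail with probability at most $(e^2/27)^{k/q}\le e^{-k/q}$. Take a union bound over pairs.
\end{proof}

\subsection{Combinatorial Auctions}

Valuations are monotone, vanish on $\emptyset$, and take values of $\poly(m)$ bits. A valuation $v$ is \emph{subadditive} if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is \emph{submodular} if $v(S\cup T)+v(S\cap T)\le v(S)+v(T)$ for all $S,T$.

A \emph{clause} of $v$ is any vector $a\in\mathbb R_+^M$ with $a(S)\le v(S)$ for all $S$. We call $v$ \emph{XOS} if each $S$ has a clause with $a(S)=v(S)$. Submodular valuations are XOS, and XOS valuations are subadditive.

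\begin{fact}[see~\cite{Dob,BR}]\label{fact:log}
If $v$ is subadditive, each $S$ has a clause with $a(S)\ge v(S)/H_m$.
\end{fact}

Indeed, by LP duality, $\max_a a(S)$ is the cost of the cheapest fractional cover of $S$ when each set $T$ costs $v(T)$. Integral covers cost at least $v(S)$, and set cover has integrality gap at most $H_m$.

\subsection{Communication Model}

In each round, all bidders simultaneously write prefix-free messages on a shared blackboard. They may use public and private randomness. The cost $\|\pi\|$ of a protocol $\pi$ is the sum, over bidders, of the worst-case number of bits written. A referee who sees only the blackboard and the public randomness gives the output. The protocol has \emph{ratio} $\alpha$, or achieves the \emph{fraction} $1/\alpha$, if on every input the output lies in $[\sw/\alpha,\sw]$ with probability at least $2/3$.

This is the estimation problem of~\cite{Assadi}. Our protocols also output an allocation whose welfare is at least the estimate. Our lower bounds apply to finding an allocation in $r-1$ rounds, since one more round lets the bidders report the values of their bundles.

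\subsection{Tools from Information Theory}

We use three standard properties of mutual information, also in conditional form.
\begin{enumerate}
\item[(I1)] If $Y_1,\dots,Y_n$ are independent given $X$, then $\II(X;Y_1,\dots,Y_n)\le\sum_i\II(X;Y_i)$.
\item[(I2)] If $X_1,\dots,X_p$ are independent, then $\sum_j\II(X_j;Y)$ is at most the entropy of $Y$.
\item[(I3)] (Pinsker) The law of $(X,Y)$ is within total variation distance $\sqrt{\II(X;Y)}$ of the product of its marginals.
\end{enumerate}

\section{Main Result, Part I: The Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $n,m,r\ge1$ and $1\le\ell\le m$. Any $r$-round protocol for $n$ XOS bidders and $m$ items with ratio at most $\as(n,m/\ell,r)/100$ has cost at least $2^\ell$.
\end{theorem}

\subsection{A Hard Input Distribution}

As a warm up, consider one round. There are $k$ coordinates, each with $q-1$ shared items and one private item per bidder. In each coordinate, a bidder sees her private item and the shared items in random order. Thus every word in $[q]^k$ names a bundle. She values the bundles named by a random half of a large code. One codeword names exactly her private items, and a hidden bit $B$ decides whether she values this bundle. She cannot tell which codeword it is.

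For $r$ rounds, we nest this construction in a tree of height $r$. The parameters are positive integers $k,p,g$, $q\ge2$, and $h\le r$.

\paragraph{Active heights.} Each coordinate $c\in[k]$ is \emph{active} at exactly $h$ of the heights $1,\dots,r$, always including height $1$. To choose them, go through the coordinates in order, and make each one inactive at the next $r-h$ heights in the cyclic order on $\{2,\dots,r\}$. Then at most $\lceil\delta k\rceil$ coordinates are inactive at any one height, where
\[
\delta=\frac{r-h}{r-1}\qquad(\delta=0\text{ if }r=1).
\]

\paragraph{Items and bidders.} Let $\Sigma=[g]\cup\Sigma_0$, where $\Sigma_0$ consists of $q-1$ further symbols. For $0\le t\le r$, let $M_{t,c}=\Sigma^\nu$, where $\nu$ counts the active heights of $c$ up to $t$. So $M_{t,c}=M_{t-1,c}\times\Sigma$ if $c$ is active at $t$, and $M_{t,c}=M_{t-1,c}$ otherwise. Let $M_t$ be the disjoint union of these sets over $c$.

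The item set is $M=M_r$, and the bidders are the $n=g^h$ strings $i\in[g]^h$. If $t$ is the $\nu$-th active height of $c$, we write $i(t,c)=i_\nu$.

\paragraph{Patterns and trees.} A \emph{pattern} $\tau$ at height $t$ consists of injections
\[
\tau_{j,c}:M_{t-1,c}\to M_{t-1,c}\times[q]\qquad(j\in[p],\ c\text{ active at }t).
\]
We use one of two pattern distributions throughout an instance. The \emph{code pattern} is $\tau_{j,c}(x)=(x,\chi_j(c))$, for fixed words $\chi_1,\dots,\chi_p$. In the \emph{random pattern}, needed only in Section~\ref{sec:submod}, the $\tau_{j,c}$ are independent uniform injections.

A bidder's input is a complete $p$-ary tree with a bit at each leaf. A node at height $t\ge1$ has a \emph{label} $(\tau,\phi)$. Here $\tau$ is a pattern, and $\phi$ consists of injections $\phi_c:M_{t-1,c}\times[q]\to M_{t,c}$ for the active $c$.

\medskip
\noindent\textbf{Distribution $\D_t$.} It outputs a bit $B$ and one tree of height $t$ per bidder. In $\D_0$, the bit $B$ is uniform and every tree is a single leaf holding $B$. For $t\ge1$:
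\begin{enumerate}
\item Sample $(B,X_1,\dots,X_n)\sim\D_{t-1}$.
\item Independently, sample a \emph{frame} $F=(\tau,J,\sigma)$ with independent parts: a pattern $\tau$, a uniform $J\in[p]$, and a uniform permutation $\sigma_c$ of $M_{t,c}$ for each active $c$.
\item For each bidder $i$ and active $c$, fix a bijection
\[
\beta:M_{t-1,c}\times[q]\to M_{t-1,c}\times(\{i(t,c)\}\cup\Sigma_0)
\quad\text{with}\quad \beta(\tau_{J,c}(x))=(x,i(t,c)),
\]
chosen without looking at $\sigma$. Put $\phi_c=\sigma_c\circ\beta$. The root of bidder $i$ gets the label $\Phi_i=(\tau,\phi)$.
\item The $J$-th subtree of bidder $i$ is $X_{i,J}=X_i$. Every other subtree $X_{i,j}$ is a fresh independent sample from the marginal law of $X_i$.
\end{enumerate}

Given $(\tau,J)$, the maps $\phi_c$ of one bidder are independent uniform injections. By induction, this gives the following.

\begin{observation}\label{obs:local}
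For each $i$, the index $J$ is independent of $\Phi_i$. Within one bidder's tree, all patterns, maps $\phi_c$, and leaf bits are independent, and each $\phi_c$ is a uniform injection.
\end{observation}

\paragraph{Regions and windows.} The edge from a node at height $t$ to its $j$-th child defines an injection $M_{t-1}\to M_t$. It is $\phi_c\circ\tau_{j,c}$ on active coordinates and the identity on the others. For a node $u$ at height $t$, composing these maps up to the root gives an injection $\iota_u:M_t\to M$.

The \emph{region} of $u$ is $P_u=\iota_u(M_t)$. The region of a leaf has one item in each coordinate. The \emph{window} $U_u\subseteq P_u$ of an internal node consists of the range of $\iota_u\circ\phi_c$ on each active coordinate, and all of $P_u$ on the others. It contains the regions of all children of $u$.

The indices $J$ of the $r$ frames trace a root-to-leaf path, whose nodes we call \emph{special}. The special leaf holds $B$. Any other leaf \emph{branches off} at the height of its lowest special ancestor.

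The frames also give each item of coordinate $c$ an \emph{address} in $\Sigma^h$. At an active height, the address of $\sigma_c(x,s)$ is the address of $x$ followed by $s$. Inactive heights leave addresses unchanged. Call an item \emph{private} if its address lies in $[g]^h$, and \emph{shared} otherwise. There are exactly $nk$ private items.

\begin{observation}\label{obs:global}
(i) The region of bidder $i$'s special leaf consists of the $k$ items with address $i$. (ii) If $u$ is special and $u'$ is its special child, every private item of $U_u$ lies in $P_{u'}$.
\end{observation}
\begin{proof}
On an active coordinate, the special edge maps $x$ to $\sigma_c(x,i(t,c))$, and the rest of the range of $\phi_c$ is $\sigma_c(M_{t-1,c}\times\Sigma_0)$. Higher special edges only append symbols to addresses. On an inactive coordinate, $U_u$ and $P_{u'}$ coincide.
\end{proof}

With the code pattern, we give bidder $i$ the XOS valuation
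\[
v_i(S)=\max\{|S\cap P_u| : u\text{ is a leaf of her tree holding }1\},\qquad \max\emptyset=0 .
\]

\begin{lemma}\label{lem:gap}
Let $g=rq^2$ and use a code with agreement $b$. There are at most $2nk/q$ shared items, so $|M|\le2nk$. If $B=1$, then $\sw=nk$. If $B=0$, then $\sw\le n\,(2k/q+b+\lceil\delta k\rceil)$.
\end{lemma}
\begin{proof}
The number of shared items is $k((g+q-1)^h-g^h)\le nk(e^{1/q}-1)\le 2nk/q$. The case $B=1$ follows from Observation~\ref{obs:global}(i).

If $B=0$, each leaf holding $1$ branches off at some height $t$, through a child $j\ne J$. Suppose $c$ is active at $t$ and $\chi_j(c)\ne\chi_J(c)$. Then the leaf's item in coordinate $c$ is shared, by Observation~\ref{obs:global}(ii). So the leaf has at most $b+\lceil\delta k\rceil$ private items. Each shared item adds at most $1$ to the welfare.
\end{proof}

\subsection{The Lower Bound for Distribution $\D_r$}

The first round says almost nothing about the special subtrees. The bidders can therefore sample its transcript publicly and skip it.

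\begin{lemma}\label{lem:elim}
For either pattern distribution, a $t$-round protocol $\pi$ guesses $B$ on $\D_t$ with probability at most $\frac12+t\sqrt{\|\pi\|/p}$. In particular, success probability $3/5$ on $\D_r$ in $r$ rounds requires $\|\pi\|\ge p/(100r^2)$.
\end{lemma}
\begin{proof}
We use induction on $t$; the case $t=0$ is clear. By averaging, assume $\pi$ is deterministic. Let $\Pi=(\Pi_1,\dots,\Pi_n)$ be its first-round messages, and let $C_i$ be the maximum length of $\Pi_i$. Write $X=(B,X_1,\dots,X_n)$ for the sample of $\D_{t-1}$.

Given $(X,F)$, the trees are independent, and the law of tree $i$ depends only on $(X_i,F)$. By (I1),
\[
\II(X;\Pi\mid F)\le\sum_i\II(X_i;\Pi_i\mid F).
\]
The subtrees $X_{i,1},\dots,X_{i,p}$ are i.i.d.\ and independent of $F$. The message $\Pi_i$ is a function of these subtrees and $\Phi_i$. Hence the $i$-th term equals $\mathbb E\,[I(\Phi_i,J)]$, where $I(\varphi,j)=\II(X_{i,j};\Pi_i\mid\Phi_i=\varphi)$. By (I2), $\sum_jI(\varphi,j)\le C_i$. Since $J$ is uniform and independent of $\Phi_i$, the term is at most $C_i/p$. As $X$ is independent of $F$, we conclude that $\II(X;F,\Pi)\le\|\pi\|/p$.

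Fixing $\Pi$ constrains each tree separately. So given $(X,F,\Pi)$, the trees remain independent, and the law of tree $i$ depends only on $(X_i,F,\Pi_i)$.

This yields a $(t-1)$-round protocol for $\D_{t-1}$ of cost at most $\|\pi\|$. The bidders publicly sample $(F,\Pi)$ from its marginal law. Bidder $i$ privately samples her tree given $(X_i,F,\Pi_i)$; if this condition has probability zero, she sends arbitrary legal messages. They then run $\pi$ from its second round.

If $(X,F,\Pi)$ had its true joint law, this protocol would succeed exactly as often as $\pi$. In the simulation, $X$ is instead independent of $(F,\Pi)$. By (I3), this loses at most $\sqrt{\|\pi\|/p}$, and the induction hypothesis finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\alpha=\as(n,m/\ell,r)$. We may assume $\alpha\ge100$, since ratios are at least $1$. Set
\[
q=\lfloor\alpha/8\rfloor,\quad g=rq^2,\quad h=r-\lfloor(r-1)/q\rfloor,\quad k=20qr\lceil\ell\rceil,\quad p=\lfloor e^{10r\ell}\rfloor,
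\]
and take the code of Fact~\ref{fact:code}. Then $\delta\le1/q$ and $h\le r(1-1/\alpha)+1$. Using $r\le2^r$, the number of bidders in the instance is
\[
n'=g^h\le(2q^2)^r\,r^{\,r(1-1/\alpha)}\le32^{-r}\min\{n,\ m/(\ell\alpha)\}.
\]
The number of items is at most $2n'k\le10r\cdot32^{-r}m\le m$. We pad the instance with bidders and items of no value.

By Lemma~\ref{lem:gap}, the welfare is $n'k$ if $B=1$ and at most $6n'k/q$ if $B=0$. Since $\alpha/100<q/6$, the protocol determines $B$ with probability $2/3$. By Lemma~\ref{lem:elim}, its cost is at least $p/(100r^2)\ge2^\ell$.
\end{proof}

\begin{remark}\label{rem:rs}
For fixed $r$ and $C$, and $n\ge m$, cost $m^C$ forces ratio $\Omega(m^{1/(2r+1)})$ with no logarithmic loss. Take $h=r$, $g=rq^2$, and a prime $q=k=\Theta(m^{1/(2r+1)})$ with $2kg^r\le m$. Use the Reed--Solomon code of degree $D$, which has $p=q^{D+1}$ words and agreement $D$. Lemma~\ref{lem:gap} gives a gap of $q/(D+2)$, and $p/(100r^2)>m^C$ for a large constant $D$.
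\end{remark}

\section{Main Result, Part II: A Matching Protocol}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $1\le\ell\le m$ and $\alpha=\as(n,m/\ell,r)$. There is a deterministic $r$-round protocol of cost $m^{O(\ell)}\poly(n,r)$ with ratio $O(\alpha)$ for XOS bidders and $O(\alpha+\log m)$ for subadditive bidders.
\end{theorem}

\subsection{The Protocol}

We treat all value scales at once by working in $E=M\times(0,\infty)$, with Lebesgue measure on each half-line. A clause $a$ corresponds to the set $E(a)=\{(j,\omega):\omega\le a_j\}$, of measure $a(M)$. Given one clause per bidder, assign each item to a bidder with the largest entry for it. The resulting welfare is at least the measure of the union of the sets $E(a)$.

The protocol has a real parameter $N\in[1,m]$. It competes with allocations that serve at most $N$ bidders. Below, $s,w,x,y,\theta$ are step functions on $E$, and $\xi=1/(1000nm)$.

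\medskip
\noindent\textbf{Protocol $\mathsf{Shares}(N)$.} Start with weights $w^1\equiv1$ and shares $s_i^1\equiv1/N$. For $t=1,\dots,r$:
\begin{enumerate}
\item Bidder $i$ announces a finitely supported distribution $\mu_i^t$ on her clauses. Put
\[
x_i^t(e)=\Pr_{a\sim\mu_i^t}[e\in E(a)],\qquad \theta_i^t=\frac{rs_i^t}{rs_i^t+x_i^t}\in(0,1].
\]
She chooses $\mu_i^t$ so that every clause $a$ of $v_i$ satisfies
\begin{equation}\label{eq:foc}
\int_{E(a)}w^t\theta_i^t\ \le\ \int_E w^t\theta_i^tx_i^t+\xi\,v_i(M).
\end{equation}
\item Everyone computes
\[
y^t=\frac1r\sum_ix_i^t,\qquad w^{t+1}=w^t\exp(-y^t),\qquad s_i^{t+1}=\frac12\Big(s_i^t+\frac{x_i^t}{ry^t}\Big).
\]
Shares stay unchanged where $y^t=0$.
\end{enumerate}
The referee picks one announced clause per bidder so that the union has maximum measure. She outputs this measure and the corresponding allocation.

\medskip
By induction, the shares of any set of at most $N$ bidders sum to at most $1$ at every point. Also, every share is at least $2^{-r}/N$.

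\begin{lemma}\label{lem:message}
Condition~\eqref{eq:foc} can be met with a message of $\poly(m,n,r)$ bits.
\end{lemma}
\begin{proof}
We drop the indices and assume $v(M)>0$. Call a clause a \emph{grid clause} if its entries are multiples of $\xi v(M)/(2m)$. Among distributions on the finitely many grid clauses, maximize
\[
\int_E w\cdot rs\cdot\ln\Big(1+\frac{x}{rs}\Big).
\]
The derivative of the integrand in $x$ is $w\theta$. Moving toward a grid clause $a$ cannot help, so $\int_{E(a)}w\theta\le\int_E w\theta x$. Rounding an arbitrary clause down to the grid removes measure at most $\xi v(M)/2$. As $w\theta\le1$, this gives~\eqref{eq:foc} with half of the allowed error.

The function $x$ is determined by $2m^2/\xi$ numbers. By Carath\'eodory's theorem, it is realized by a distribution on at most $2m^2/\xi+1$ grid clauses. Both $\theta$ and $\theta x$ are $2^rN$-Lipschitz in $x$, and both integrals involve only $M\times(0,v(M)]$. So we may truncate the probabilities to $O(r+\log(mn))$ bits, moving the leftover mass to the zero clause, within the other half of the error.
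\end{proof}

\subsection{Analysis of the Protocol}

Define
\[
z=1-w^{r+1},\qquad W_t=\int_E(1-w^{t+1}),\qquad W=W_r=\int_Ez .
\]
The referee's output is at least $W$. Indeed, let each bidder independently draw a clause from $\frac1r\sum_t\mu_i^t$. A point is then uncovered with probability $\prod_i(1-\frac1r\sum_tx_i^t)\le w^{r+1}$.

We first charge the right side of~\eqref{eq:foc} to the growth of $W_t$.

\begin{lemma}\label{lem:progress}
For any set $I$ of at most $N$ bidders, $\frac1r\sum_{i\in I}\int_Ew^t\theta_i^tx_i^t\le W_t-W_{t-1}$.
\end{lemma}
\begin{proof}
The function $(s,x)\mapsto sx/(s+x)$ is increasing, concave, and homogeneous, hence superadditive. At each point, $\sum_{i\in I}rs_i^t\le r$ and $\sum_{i\in I}x_i^t\le ry^t$. Therefore
\[
\frac1r\sum_{i\in I}\theta_i^tx_i^t\le\frac{y^t}{1+y^t}\le1-\exp(-y^t).
\]
Multiply by $w^t$ and integrate.
\end{proof}

Next, a share grows quickly in any round where both $\theta_i^t$ and $y^t$ are small. This cannot happen often.

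\begin{lemma}\label{lem:growth}
Fix a bidder $i$ and a point of $E$, and let $\theta_t,y_t$ be the values of $\theta_i^t,y^t$ there. With the convention $0^0=1$,
\[
\prod_{t=1}^r\max\Big\{1,\ \frac{1}{\theta_t\,y_t^{1-\theta_t}}\Big\}\le2^rN .
\]
\end{lemma}
\begin{proof}
Let $G_t=2s_i^{t+1}/s_i^t\ge1$. Shares are at most $1$, so $\prod_tG_t\le2^rN$. If $y_t=0$, then $\theta_t=1$ and the $t$-th factor is $1$. Otherwise, the weighted AM--GM inequality gives
\[
G_t=1+\frac{1-\theta_t}{\theta_ty_t}=\frac{\theta_ty_t+(1-\theta_t)}{\theta_ty_t}\ge\frac{y_t^{\theta_t}}{\theta_ty_t}.\qedhere
\]
\end{proof}

We now define item prices and bidder utilities:
\[
\rho_j=\int_0^\infty z(j,\omega)\,d\omega,\qquad u_i=\frac1r\sum_t\int_Ew^t\theta_i^tx_i^t+\xi\,\sw .
\]
By Lemma~\ref{lem:progress}, for $|I|\le N$,
\begin{equation}\label{eq:budget}
\rho(M)=W,\qquad\sum_{i\in I}u_i\le W+\xi n\,\sw .
\end{equation}

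\begin{lemma}\label{lem:dual}
Let $\theta,y\in(0,\frac12]$ satisfy $(r/y)^{1-\theta}\ge4\theta N^{1/r}$. For every bidder $i$, clause $a$ of $v_i$, and set $S$,
\[
a(S)\le\frac2y\,\rho(S)+\frac2\theta\,u_i .
\]
\end{lemma}
\begin{proof}
Fix a point of $E$. We claim that $\sum_ty_t>y$ or $\frac1r\sum_t\theta_t>\theta$. Suppose neither holds, and put $\Delta=\sum_t(1-\theta_t)\ge r(1-\theta)\ge y$. By AM--GM,
\[
\prod_t\theta_t\le\theta^r,\qquad \prod_ty_t^{1-\theta_t}\le\Big(\frac y\Delta\Big)^\Delta\le\Big(\frac y{r(1-\theta)}\Big)^{r(1-\theta)}.
\]
Since $(1-\theta)^{1-\theta}>\frac12$, Lemma~\ref{lem:growth} gives $4\theta N^{1/r}>(r/y)^{1-\theta}$, a contradiction.

Let $\kappa=\frac1r\sum_tw^t\theta_i^t$. If $\sum_ty_t>y$, then $z\ge y/2$. Otherwise all $w^t\ge\frac12$, and the claim gives $\kappa\ge\theta/2$. Hence $1\le2z/y+2\kappa/\theta$ everywhere. Restrict $a$ to $S$ and integrate over $E(a)$. We have $\int_{E(a)}z\le\rho(S)$, and $\int_{E(a)}\kappa\le u_i$ by~\eqref{eq:foc}.
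\end{proof}

For XOS bidders, one choice of $(\theta,y)$ suffices. For subadditive bidders, applying Fact~\ref{fact:log} directly would multiply the ratio by $\log m$. We avoid this by using a whole range of choices.

\begin{lemma}\label{lem:subadd}
Let $A\ge\max\{r,H_m\}$ satisfy $N^{1/r}\le rA^2$. If $v_i$ is subadditive, then $v_i(S)\le36A\rho(S)+272Au_i$ for every $S$.
\end{lemma}
\begin{proof}
For $1\le\lambda\le A$, take $\theta=\lambda/(2A)$ and $y=1/(9A\lambda^4)$. Note that
\[
(rA)^\theta\le A^{\lambda/A}=(A/\lambda)^{\lambda/A}\lambda^{\lambda/A}\le\tfrac32\lambda .
\]
So $(r/y)^{1-\theta}\ge3\lambda^2(rA)^{1-\theta}\ge2\lambda rA\ge4\theta N^{1/r}$. By Lemma~\ref{lem:dual}, all clauses $a$ and sets $T$ satisfy
\begin{equation}\label{eq:scales}
a(T)\le18A\lambda^4\rho(T)+4Au_i/\lambda .
\end{equation}

Let $L=\lfloor\log_2A\rfloor$ and $S_{-1}=S$. For $l=0,\dots,L$, define prices $\pi_l=36A\cdot16^l\rho$. Let $S_l$ maximize $v_i(T)-\pi_l(T)$ over $T\subseteq S_{l-1}$. For $T\subseteq S_l$, subadditivity and optimality give
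\[
v_i(T)\ge v_i(S_l)-v_i(S_l\setminus T)\ge\pi_l(T).
\]
Thus $\pi_l$ restricted to $S_l$ is a clause. By~\eqref{eq:scales} with $\lambda=2^l$, we get $\pi_l(S_l)\le\frac12\pi_l(S_l)+4Au_i2^{-l}$, that is, $\pi_l(S_l)\le8Au_i2^{-l}$.

Optimality also gives $v_i(S_{l-1})-v_i(S_l)\le\pi_l(S_{l-1})$. The right side is $36A\rho(S)$ for $l=0$, and $16\pi_{l-1}(S_{l-1})$ for $l\ge1$. Summing,
\[
v_i(S)-v_i(S_L)\le36A\rho(S)+256Au_i .
\]
Finally, by~\eqref{eq:scales} with $\lambda=2^L$, every clause has $a(S_L)\le8Au_i2^{-L}\le16u_i$. Fact~\ref{fact:log} then gives $v_i(S_L)\le16H_mu_i\le16Au_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Assume $m\ge2$. We may also assume $r\le\lceil\log_2m\rceil$, since this many rounds already make $\alpha\le2$. Run $\mathsf{Shares}(N)$ with
\[
N=\min\{n,\ m/(\ell\alpha)\}=\big(\alpha^2r^{1-1/\alpha}\big)^r .
\]
In the first round, each bidder also reports her values for all sets of at most $\lceil\ell\rceil$ items. The referee computes the best allocation that uses only such sets. Let $W'$ be its welfare. She returns the better of the two answers.

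Let $(O_i)$ be an optimal allocation, and let $I=\{i:|O_i|>\alpha\ell\}$, so that $|I|\le N$. Every other bundle splits into $\lceil\alpha\rceil$ reported sets. By subadditivity, $\sum_{i\notin I}v_i(O_i)\le\lceil\alpha\rceil W'$.

For XOS bidders, take $\theta=y=1/(3\alpha)$. Since $\theta^\theta\ge2/3$,
\[
(r/y)^{1-\theta}=3\alpha\,\theta^\theta\,r^{1-\theta}\ge2\alpha r^{1-1/\alpha}\ge4\theta N^{1/r}.
\]
Lemma~\ref{lem:dual} gives $v_i(O_i)\le6\alpha(\rho(O_i)+u_i)$. Set $A=\alpha$ in this case. For subadditive bidders, apply Lemma~\ref{lem:subadd} with $A=\max\{\alpha,r,H_m\}$.

In both cases, summing over $I$ and using~\eqref{eq:budget} yields
\[
\sw\le\lceil\alpha\rceil W'+308AW+272A\xi n\,\sw .
\]
As $A\le m$, the last term is below $\sw/3$. Hence $\sw=O(A)\cdot\max\{W,W'\}$.
\end{proof}

\section{The Threshold for Efficient Allocations}

\begin{theorem}\label{thm:threshold}
Fix $\gamma,\eps>0$. Let $r=\lceil\gamma\ln m/\ln\ln m\rceil$ and $\delta_0=\max\{0,1-1/\gamma\}$. For XOS bidders and all large $m$:
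\begin{enumerate}
\item[(i)] A deterministic $r$-round protocol of polynomial cost achieves the fraction $\max\{\delta_0/2,\ \delta_0-1/e\}-\eps$.
\item[(ii)] Any $r$-round protocol that achieves the fraction $1-e^{-\delta_0}+\eps$ has cost $m^{\Omega(\log m)}$, even with at most $m$ bidders.
\end{enumerate}
\end{theorem}

In particular, for the fraction $1-1/e-\eps>0$, any $\gamma>1/\eps$ suffices, and $\gamma\ge1/(e\eps)$ is necessary.

\begin{proof}[Proof of (i)]
Assume $\gamma>1$ and run $\mathsf{Shares}(m)$. Fix a bidder and a point of $E$. Call round $t$ \emph{light} if $y_t\le(\ln r)/r$. By Lemma~\ref{lem:growth},
\[
\frac1r\sum_{t\text{ light}}(1-\theta_t)\le\frac{\ln(2m^{1/r})}{\ln(r/\ln r)}=\frac1\gamma+o(1).
\]
Every other round multiplies $w^t$ by at most $e^{-(\ln r)/r}$, so the weights of those rounds sum to $O(r/\ln r)$. Hence, uniformly over bidders and points,
\begin{equation}\label{eq:loss}
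\frac1r\sum_tw^t(1-\theta_i^t)\le\frac1\gamma+o(1).
\end{equation}

At most $m$ bidders receive items in an optimal allocation $(O_i)$. For each of them, take a clause $a_i$ supported on $O_i$ with $a_i(O_i)=v_i(O_i)$. The sets $E(a_i)$ are disjoint and have total measure $\sw$. So $\sum_i\int_{E(a_i)}w^t\ge\sw-W_{t-1}$. By~\eqref{eq:foc} and Lemma~\ref{lem:progress},
\[
W_t-W_{t-1}\ge\frac{\sw-W_{t-1}}r-\eta_t,\qquad
\eta_t=\frac1r\Big(\sum_i\int_{E(a_i)}w^t(1-\theta_i^t)+\xi n\,\sw\Big).
\]
By~\eqref{eq:loss}, $\eta:=\sum_t\eta_t\le(1/\gamma+o(1))\,\sw$. Solving the recurrence gives $W\ge(1-1/e)\,\sw-\eta$. Summing it instead gives $W\ge\sw-W-\eta$. These are the two claimed bounds.
\end{proof}

For (ii), we sharpen Lemma~\ref{lem:gap} by counting collisions on the inactive coordinates.

\begin{proof}[Proof of (ii)]
Use $\D_r$ with the code of Fact~\ref{fact:code}, a large constant $q$, and
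\[
g=rq^2,\quad k=q\lceil\ln^4m\rceil,\quad p=\lceil e^{\ln^2m}\rceil,\quad h=\min\Big\{r,\Big\lfloor\frac{\ln(m/2k)}{\ln g}\Big\rfloor\Big\}.
\]
With $n=g^h$, there are at most $2nk\le m$ items, and $\delta=\delta_0+o(1)$.

Condition on $B=0$ and on all frames. The welfare is at most the largest union of regions of non-special leaves, one leaf per bidder. Fix one of the at most $p^{rn}$ choices of leaves, and suppose the leaf of bidder $i$ branches off at height $t_i$.

Call $(i,c)$ \emph{free} if $c$ is inactive at $t_i$. As in Lemma~\ref{lem:gap}, the shared items and the pairs that are not free contribute at most $5nk/q$ to the union. There are at most $n\lceil\delta k\rceil$ free pairs. Their items are independent by Observation~\ref{obs:local}, since non-special subtrees are fresh samples. Moreover, each is uniform on a set of at least $g$ items. To see this, recall that height $1$ is active. The node at the largest active height below $t_i$ is not special, so it applies a uniform injection. All maps above it are fixed by the frames.

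Let $\lambda_x$ be the expected number of free pairs that hit the private item $x$. Since $0\le e^{-s}-(1-s)\le s^2$ on $[0,1]$, this item is hit with probability at most $1-e^{-\lambda_x}+\lambda_x/g$. By Jensen's inequality, the expected number of private items hit is at most $nk(1-e^{-\delta}+1/k+1/g)$. By McDiarmid's inequality, this bound is exceeded by $nk/q$ with probability at most $e^{-2nk/q^2}=o(p^{-rn})$.

A union bound now shows that $\sw\le nk(1-e^{-\delta}+8/q)$ with probability $1-o(1)$. When $B=1$, we have $\sw=nk$. So for $q>8/\eps$, the protocol guesses $B$ with probability $2/3-o(1)$, and Lemma~\ref{lem:elim} applies.
\end{proof}

\section{A Lower Bound for Submodular Bidders}\label{sec:submod}

\begin{theorem}\label{thm:submod}
Fix integers $d\ge r\ge1$. For every large integer $x$, there are
\[
n=\Theta\big(x^{2r(d+1)/(d+1-r)}\big)\qquad\text{and}\qquad m=\Theta\big(nx^{2d+1}\big)
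\]
such that any $r$-round protocol for $n$ submodular bidders and $m$ items with ratio below $x/(4r)$ has cost $\Omega(2^x)$.
\end{theorem}

The ratio here is $\Theta(n^{1/(2r)-1/(2d+2)})$. As $d$ grows, its exponent tends to that of Theorem~\ref{thm:upper}. In terms of items, $d=2r-1$ gives $\Omega(m^{1/(8r-1)})$.

A submodular bidder can combine items from many leaves, so small pairwise intersections no longer keep her value low. Her valuation must instead be small on the whole set $P_u\setminus U_u$, for every node $u$. We first build such functions in general.

\subsection{A Submodular Set-Cover Function}

Fix $d\ge1$, and put $\Lambda=2^{d+3}$ and $\zeta=\Lambda^{-2d-2}$. Let $\{Z_u\}$ be a finite indexed family of subsets of $M$. For a set $T$ of indices and parameters $k,x\ge1$, define
\[
Z_T=\bigcap_{u\in T}Z_u\quad(Z_\emptyset=M),\qquad b_T=k\,x^{-|T|}\zeta^{\binom{|T|}2}.
\]
The numbers $b_T$ are nonincreasing in $|T|$ and satisfy
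\begin{equation}\label{eq:b}
b_{T\cup T'}\,b_{T\cap T'}=\zeta^{|T\setminus T'|\cdot|T'\setminus T|}\,b_T\,b_{T'} .
\end{equation}

\begin{lemma}\label{lem:cover}
Suppose $|Z_T|\le b_T$ whenever $d<|T|\le2d$. Then there is a monotone submodular function $f$ on $M$ such that:
\begin{enumerate}
\item[(i)] $0\le f(S)\le|S|$ for all $S$, and $f(Z_u)\le k/x$ for all $u$;
\item[(ii)] $f(S)\ge\frac34|S|$ for every $S$ that has $|S\cap Z_T|\le b_T$ for all $|T|\le d$.
\end{enumerate}
\end{lemma}
\begin{proof}
By a \emph{family} we mean an antichain $\G$ of index sets of size at most $d$. It covers $Z(\G)=\bigcup_{T\in\G}Z_T$. The \emph{load} of an index set $R$ is $\sum_{T\in\G,\,T\supseteq R}b_T$. The family is \emph{$\lambda$-sparse} if every $R$ has load at most $\lambda b_R$. Define
\[
\psi(T,T')=\Lambda^{2d+1-|T|-|T'|}\,b_{T\cup T'},\qquad
\cost(\G)=\sum_{T\in\G}b_T-\sum_{\{T,T'\}\in\binom{\G}{2}}\psi(T,T'),
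\]
and
\[
f(S)=\min\{\cost(\G)+|S\setminus Z(\G)| : \G\text{ is a $4$-sparse family}\}.
\]
This function is monotone. We establish the other properties in four steps.

\emph{Step 1: the correction is small.} Let $\G$ be $4$-sparse and $T\in\G$. Group the other members $T'$ by $R=T\cap T'$. They are incomparable with $T$, so~\eqref{eq:b} gives $b_{T\cup T'}\le\zeta b_Tb_{T'}/b_R$. Therefore
\begin{equation}\label{eq:small}
\sum_{T'\in\G\setminus\{T\}}\psi(T,T')\le\Lambda^{2d+1}\cdot2^d\cdot4\zeta\,b_T=b_T/2 .
\end{equation}
Hence $\cost(\G)\ge\frac34\sum_{T\in\G}b_T$, which proves $f\ge0$ and (ii). The empty family and the family $\{\{u\}\}$ give the rest of (i).

\emph{Step 2: every minimizer is $2$-sparse.} Suppose $R$ has load $L>2b_R$. Then $R\notin\G$, and $R$ is a proper subset of some member. Replace all members containing $R$ by $R$ itself. The result is a family that covers at least as much, and no load has increased. By~\eqref{eq:small}, the cost changes by at most $b_R-L/2<0$.

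\emph{Step 3: $f(S\cup Z_T)\le f(S)+b_T$ whenever $|T|\le2d$.} For $|T|>d$, this follows from $|Z_T|\le b_T$. Otherwise, take a minimizer $\G$ for $S$. If some member is a subset of $T$, then $Z_T$ is already covered. If not, delete the members containing $T$ and add $T$. The new family is $3$-sparse. By~\eqref{eq:small}, its cost is larger by at most $b_T$.

\emph{Step 4: submodularity.} Let $\G,\G'$ be minimizers for $S,S'$. Put $\cC=\G\cap\G'$. Let $\cB$ consist of the members of $\G$ that properly contain a member of $\G'$, and let $\cA=\G\setminus(\cB\cup\cC)$. Define $\cB'$ and $\cA'$ symmetrically.

Since $\G$ and $\G'$ are antichains, $\cC$ is disjoint from $\cB$ and $\cB'$. For the same reason, every member of $\cB$ properly contains a member of $\cA'$, and every member of $\cB'$ properly contains a member of $\cA$. Also,
\[
\G_\vee=\cA\cup\cA'\cup\cC\qquad\text{and}\qquad\G_\wedge=\cB\cup\cB'\cup\cC
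\]
are antichains. Both are $4$-sparse by Step 2. Writing $Y=Z(\G)$ and $Y'=Z(\G')$, we have
\[
Y\cup Y'=Z(\G_\vee),\qquad Y\cap Y'\subseteq Z(\G_\wedge)\cup\bigcup_{T\in\cA,\,T'\in\cA'}Z_{T\cup T'} .
\]
Checking one item at a time shows that
\[
|(S\cup S')\setminus(Y\cup Y')|+|(S\cap S')\setminus(Y\cap Y')|\le|S\setminus Y|+|S'\setminus Y'| .
\]

Write $\psi(\cA,\cB)$ for the sum of $\psi$ over $\cA\times\cB$, and similarly for other pairs. Use $\G_\vee$ for $S\cup S'$. For $S\cap S'$, use $\G_\wedge$ and add the sets $Z_{T\cup T'}$ by Step 3, at total cost at most $\psi(\cA,\cA')/\Lambda$. It therefore suffices to prove that
\[
\Delta:=\cost(\G)+\cost(\G')-\cost(\G_\vee)-\cost(\G_\wedge)\ \ge\ \psi(\cA,\cA')/\Lambda .
\]
Expanding the costs gives
\[
\Delta=\psi(\cA,\cA')+\psi(\cB,\cB')-\psi(\cA,\cB)-\psi(\cA',\cB').
\]

Fix $T\in\cA$ and $T'\in\cA'$, and let $Q=T\cup T'$. If $V\in\cB$ properly contains $T'$, then $T\cup V=Q\cup V$ and $|V|>|T'|$. By~\eqref{eq:b},
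\[
\psi(T,V)\le\frac{\psi(T,T')}\Lambda\cdot\frac{b_V}{b_{Q\cap V}} .
\]
The set $Q\cap V$ lies between $T'$ and $Q$, so it takes at most $2^d$ values. As $\G$ is $2$-sparse, the sum over all such $V$ is at most $2^{d+1}\psi(T,T')/\Lambda=\psi(T,T')/4$. Summing over $T$ and $T'$ gives $\psi(\cA,\cB)\le\psi(\cA,\cA')/4$. The same bound holds for $\psi(\cA',\cB')$. Hence $\Delta\ge\psi(\cA,\cA')/2$, as required.
\end{proof}

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:submod}]
Let $y$ be the least positive integer with $y^{d+1-r}\ge12(x^2/\zeta^d)^r$. Use $\D_r$ with the random pattern and
\[
h=r,\qquad q=xy/\zeta^d,\qquad g=xq,\qquad p=2^x,\qquad k=Kx^{2d+1},
\]
where $K$ is a large integer depending on $d$. Then $n=g^r$ has the stated order, and $y^{d+1}\ge12n$. For large $x$, we have $y\ge6$, and the number of shared items is at most $nk(e^{r/x}-1)\le2rnk/x$. In particular, $nk\le m\le2nk$.

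Consider one bidder's tree. For a leaf $u$, define $U_u=P_u$ if it holds $1$, and $U_u=\emptyset$ otherwise. For every non-root node $u$, let $Z_u=P_u\setminus U_u$. Call the tree \emph{good} if
\begin{enumerate}
\item[(a)] $|Z_T|\le b_T$ whenever $d<|T|\le2d$, and
\item[(b)] $|P_u\cap Z_T|\le b_T$ whenever $|T|\le d$ and $u$ is a leaf holding $1$.
\end{enumerate}

We claim that all $n$ trees are good with probability $1-o(1)$. In one tree, condition on the leaf bits and all maps $\phi_c$. By Observation~\ref{obs:local}, the injections $\tau_{j,c}$ on the edges remain independent and uniform. Reveal them edge by edge, in any order that puts ancestors first. In each coordinate, a newly revealed region is a uniform subset of density $1/q$ of its parent's window. So it contains any $s$ given items with probability at most $q^{-s}$, whatever was revealed before.

For $|T|\le2d$, we have $b_T\ge k(\zeta^d/x)^{|T|}=k(y/q)^{|T|}$. In case (a), this is at least $6mq^{-|T|}$. With $s=\lceil b_T\rceil$,
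\[
\Pr[\,|Z_T|\ge s\,]\le\binom ms q^{-s|T|}\le(e/6)^s\le2^{-b_T}.
\]
In case (b), the choice $T=\emptyset$ is trivial. If $T$ contains $u$ or an ancestor of $u$, then $P_u\cap Z_T=\emptyset$. Otherwise, reveal the path to $u$ first. Since $b_T\ge6kq^{-|T|}$, the same calculation with $k$ in place of $m$ gives failure probability at most $2^{-b_T}$.

There are $2^{O(x)}$ conditions in total, with a constant independent of $K$. Each has $b_T\ge K\zeta^{2d^2}x$. For large $K$, a union bound proves the claim.

A bidder with a good tree takes the function $f$ of Lemma~\ref{lem:cover} and uses the submodular valuation $v_i(S)=f(S\cap U_{\mathrm{root}})$. Its values are rationals of $O(\log m)$ bits. Any other bidder uses the zero valuation.

Suppose all trees are good. If $B=1$, the regions of the special leaves are disjoint, so $\sw\ge\frac34nk$ by (b) and Lemma~\ref{lem:cover}(ii).

If $B=0$, follow a private item of $U_{\mathrm{root}}$ down the special path. By Observation~\ref{obs:global}(ii), whenever it lies in the window of a special internal node, it lies in the region of the next special node. The special leaf has an empty window. So the item lies in $Z_u$ for one of the $r$ special non-root nodes $u$. By subadditivity, each bidder values all private items together at no more than $rk/x$. Each shared item adds at most $1$, so $\sw\le3rnk/x$.

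Thus a protocol with ratio below $x/(4r)$ guesses $B$ with probability $2/3-o(1)$. By Lemma~\ref{lem:elim}, its cost is $\Omega(2^x)$.
\end{proof}

\section{Conclusion}

Equation~\eqref{eq:alpha} describes the value of interaction for XOS bidders, from one round up to the threshold $\ln m/\ln\ln m$ and beyond. It does the same for subadditive bidders as long as the ratio is at least $\log m$.

Some gaps remain. Our protocol gives no ratio below $O(\log m)$ for subadditive bidders. For strictly polynomial communication and $1\ll r\ll\log\log m$, a factor of at most $O((\log m)^{1/(2r+1)})$ separates our bounds. For finding an allocation without estimating its value, they match only up to one round. Theorem~\ref{thm:threshold} does not give the exact fraction as a function of $\gamma$. Finally, for submodular bidders and fixed $r$, we determine the exponent of $n$, but only place the exponent of $m$ between $1/(8r-1)$ and $1/(2r+1)$.

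\begin{thebibliography}{99}\small
\bibitem{ANRW} N.~Alon, N.~Nisan, R.~Raz, and O.~Weinstein. Welfare maximization with limited interaction. FOCS 2015.
\bibitem{Assadi} S.~Assadi. Combinatorial auctions do need modest interaction. EC 2017. arXiv:1705.01644.
\bibitem{AKS} S.~Assadi, T.~Kesselheim, and S.~Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. SODA 2021.
\bibitem{AK} S.~Assadi and S.~Khanna. Tight bounds on the round complexity of the distributed maximum coverage problem. SODA 2018.
\bibitem{BH} M.-F.~Balcan and N.~Harvey. Submodular functions: Learnability, structure, and optimization. \emph{SIAM J. Comput.}, 2018.
\bibitem{BCS} R.~Bar-Yehuda, K.~Censor-Hillel, and G.~Schwartzman. A distributed $(2+\eps)$-approximation for vertex cover in $O(\log\Delta/\eps\log\log\Delta)$ rounds. \emph{J. ACM}, 2017.
\bibitem{BR} K.~Bhawalkar and T.~Roughgarden. Welfare guarantees for combinatorial auctions with item bidding. SODA 2011.
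\bibitem{BMW} M.~Braverman, J.~Mao, and S.~M.~Weinberg. On simultaneous two-player combinatorial auctions. SODA 2018.
\bibitem{BO} M.~Braverman and R.~Oshman. A rounds vs.\ communication tradeoff for multi-party set disjointness. FOCS 2017.
\bibitem{Dob} S.~Dobzinski. Two randomized mechanisms for combinatorial auctions. APPROX 2007.
\bibitem{DNO} S.~Dobzinski, N.~Nisan, and S.~Oren. Economic efficiency requires interaction. STOC 2014.
\bibitem{DNS} S.~Dobzinski, N.~Nisan, and M.~Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. STOC 2005.
\bibitem{DS} S.~Dobzinski and M.~Schapira. An improved approximation algorithm for combinatorial auctions with submodular bidders. SODA 2006.
\bibitem{DV} S.~Dobzinski and J.~Vondr\'ak. Communication complexity of combinatorial auctions with submodular valuations. SODA 2013.
\bibitem{Feige} U.~Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM J. Comput.}, 2009.
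\bibitem{MMS} S.~Mehra, S.~Mukhopadhyay, and V.~Shah. Bipartite matching with few rounds of demand queries. arXiv:2610.18777, 2026.
\bibitem{Razborov} A.~Razborov. Lower bounds on the monotone complexity of some Boolean functions. \emph{Dokl. Akad. Nauk SSSR}, 1985.
\bibitem{Vondrak} J.~Vondr\'ak. Optimal approximation for the submodular welfare problem in the value oracle model. STOC 2008.
\bibitem{WZ} F.~Wu and L.~Zhang. Proportional response dynamics leads to market equilibrium. STOC 2007.
\end{thebibliography}

\end{document}
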